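# Tight Bounds for Approximate Vertex Cover in Random-Order Streams

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the best approximation ratio for minimum vertex cover in the single-pass semi-streaming model. It is 2, the ratio of the greedy algorithm, even if the graph is bipartite and its edges arrive in uniformly random order. For every $\epsilon>0$, finding a $(2-\epsilon)$-approximate vertex cover in this setting takes $n^{1+1/(\log\log n)^{O(1)}}$ bits. In contrast, the dual problem of maximum matching was recently shown to have a semi-streaming $(1-\epsilon)$-approximation in random order.

We also settle the $k$-party one-way communication problem on general graphs. Improving on the ratio $2-2^{1-k}$ by any constant takes messages of $n^{1+\Omega(1/\log\log n)}$ bits, which matches a protocol of Derakhshan, Ghasemi and Rajaraman for every $k$. Both proofs hide a few edges in an unknown matching of a Ruzsa–Szemerédi-type graph. A masking construction keeps the identity of that matching independent of a prefix of the stream.

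## 1 Introduction

When a graph is too large to store, one may still hope to solve a problem on it while reading its edges once. The *semi-streaming model* [11] allows $n\cdot\mathrm{polylog}(n)$ bits of memory for this task, where $n$ is the number of vertices. The edges may come in adversarial or in random order. We focus on random order, where lower bounds are the stronger statements.

**Definition 1.** A *random-order stream* for a simple graph $G$ on $[n]$ lists the edges of $G$ in a uniformly random order. A single-pass algorithm knows $n$, reads the list once, and outputs a set $K\subseteq[n]$. The output is an *$\alpha$-approximate vertex cover* if it meets every edge and $|K|\le\alpha\cdot\mathsf{opt}$, where $\mathsf{opt}$ is the minimum size of a vertex cover. Running time and access to a random string are free.

The endpoints of a greedy maximal matching form a 2-approximate vertex cover, and they take $O(n\log n)$ bits to find. This paper asks whether any semi-streaming algorithm does better.

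For matchings, the corresponding question has been answered in both orders. In adversarial order, a sequence of lower bounds [13, 14] ended with the theorem of Assadi, Jiang and Xiang [2, 3] that greedy is optimal. In random order, a sequence of algorithms [17, 5, 1] ended with the $(1-\epsilon)$-approximation of Farhadi, Hajiaghayi and Mahdavi [10]. By König's theorem, their algorithm also estimates $\mathsf{opt}$ arbitrarily well in bipartite graphs.

Less is known about finding a cover. In streams with deletions, an $\alpha$-approximation takes $\Theta(n^2/\alpha^2)$ bits [8, 19], but that lower bound relies on the deletions. Hardness under the Unique Games Conjecture [16] concerns time rather than space, and does not apply to bipartite graphs.

The closest work on vertex cover is that of Derakhshan, Ghasemi and Rajaraman [9]. They split the edges among $k$ players who speak in turn, and obtain the ratio $2-2^{1-k}+\epsilon$ with $O(n)$ communication for fixed $k$ and $\epsilon$. For $k=2$ they show that beating $3/2$ takes $n^{1+\Omega(1/\log\log n)}$ bits. This leaves a gap for every $k\ge3$, and a gap between $3/2$ and $2$ for adversarial streams. For random-order streams, we know of no earlier result that excludes a semi-streaming $(1+\epsilon)$-approximation for a fixed $\epsilon>0$.

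**Hidden induced matchings.** Our starting point is the lower bound of Assadi, Khanna, Li and Yaroslavtsev [4] for linear sketches of matchings, which builds on [13]. Each of many players holds a random subgraph of a Ruzsa–Szemerédi graph, that is, of a union of large induced matchings. The inputs are glued so that only one matching per player matters, and the player cannot tell which. A short message then carries little information about that matching.

In [4], this prevents the output from naming edges that are present. We use it to prevent the output from vouching for edges that are absent, as the complement of a vertex cover must.

### 1.1 Our results

Our main result is that greedy is optimal.

**Theorem 1.** *For every $\epsilon>0$ there is a constant $C$ with the following property. For every single-pass algorithm with at most $n^{1+1/(\log\log n)^C}$ bits of memory, there is an $n$-vertex bipartite graph on whose random-order stream it outputs a $(2-\epsilon)$-approximate vertex cover with probability $o(1)$.*

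This space bound exceeds $n\cdot\mathrm{polylog}(n)$. Together with [10], the theorem separates the two sides of König's theorem. One random-order pass can find a nearly maximum matching, but not the cover that certifies it.

The hidden matchings in our graphs contain only $o(n)$ edges, so the optimum covers them at negligible cost. An algorithm that has forgotten where these edges are must instead cover almost every pair where they could be. It suffices that it forgets those in a short prefix of the stream. We use several levels of edges, with steeply decreasing densities, and each level overflows the memory at its own time scale.

The main obstacle is that the sparser levels identify the hidden matchings of the denser ones, and every useful prefix contains many of their edges. We therefore add masking edges, all covered by a small set of vertices. They make the early edges of a sparse level *exactly* independent of the hidden choices, outside an event of probability $o(1)$.

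The same construction gives the exact ratio for every number of players.

**Theorem 2.** *For every $k\ge2$ and $\epsilon>0$ there is $c>0$ with the following property. For every $k$-party one-way protocol with messages of at most $n^{1+c/\log\log n}$ bits, there is an input on which it outputs a $(2-2^{1-k}-\epsilon)$-approximate vertex cover with probability $o(1)$.*

Thus the ratio in [9] is optimal for every $k$. We also show that a random-order semi-streaming algorithm cannot find an independent set of size $\epsilon n$, even if one of size $(1/2-\epsilon)n$ exists (Section 4).

**Recent related work.** The *templates* that organize our levels are a vertex cover analogue of the *blueprints* of Assadi, Jiang and Xiang [2, 3]. Our bipartite template follows their idea of using random walks. The adversarial-order case of Theorem 1 is therefore close to their work. The main new content here is the random-order lower bound and the exact ratio in Theorem 2. No theorem of [2, 3] is used in the proofs.

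Assadi and Behnezhad [1] hid an induced matching from a random prefix using XOR gadgets. This excludes the ratio $1-\Theta(1/\log n)$ for matchings. Our masking instead combines two ideas from sublinear algorithms: a small set of high-degree vertices that conceals the important edges [20], and distributions with matching moments [21]. Graphs that agree locally but have very different optima also appear in [18, 15].

### 1.2 Organization

Section 2 collects the tools: an information inequality, the communication model, the Ruzsa–Szemerédi structure, and templates. Section 3 gives the hard distribution and proves Theorem 1. Section 4 proves Theorem 2, and Section 5 concludes. Two auxiliary proofs are in Appendix A.

## 2 Preliminaries

We write $\mu(\Gamma)$ for the maximum matching size of a graph $\Gamma$. Asymptotic notation refers to $n\to\infty$, with the template and all accuracy parameters fixed.

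### 2.1 Certifying absent edges

The next lemma is our form of the hidden matching argument of [4]. It says that a short summary of many independent random sets cannot certify a large empty region in a randomly chosen one. The proof is in Appendix A.1.

**Lemma 2.1.** *Let $P_1,\dots,P_t$ be disjoint finite sets, and let $Y$ assign independent Bernoulli$(q)$ bits to their elements. Let $\Pi$ be a function of $Y$ with at most $2^s$ values. Let $\Xi$ be independent of $Y$, and let $J=J(\Xi)$ be uniform in $[t]$. For every set $A=A(\Pi,\Xi)\subseteq P_J$ and every $M>0$,*
$$\Pr\big(|A|\ge M\text{ and }Y\text{ vanishes on }A\big)\le\frac{s/t+1}{qM}.$$

### 2.2 The one-way communication model

The edges of a graph are partitioned adversarially among $k$ players with public randomness. For $i=1,\dots,k-1$, player $i$ sends one message to player $i+1$. Player $k$ then outputs a set of vertices.

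### 2.3 Ruzsa–Szemerédi graphs

We use a modular version of the construction in [12, 13]. Fix $\gamma\in(0,1/2)$, an integer $d\ge1/\gamma$, and $g\in\{\pm1\}^d$. Color the points $x\in\mathbb Z_{2d}^d$ by
$$\chi_g(x)=\begin{cases}0&\text{if }\langle g,x\rangle\bmod 2d\in\{0,\dots,d-1\},\\ 1&\text{otherwise.}\end{cases}$$
Call $x$ *borderline* if $\langle g,x\rangle$ is within cyclic distance $\gamma d$ of $0$ or $d$. Call a direction $z\in\{\pm1\}^d$ *wild* if $|\langle g,z\rangle|>\gamma d$ over the integers.

**Claim 2.2.**

1. *For every $x$, $\chi_g(x+g)=1-\chi_g(x)$.*
2. *If $x$ is not borderline and $z$ is not wild, then $\chi_g(x+z)=\chi_g(x)$.*
3. *At most a $3\gamma$ fraction of the points are borderline, and at most a $2e^{-\gamma^2d/2}$ fraction of the directions are wild.*

*Proof.* Part 1 holds because $\langle g,g\rangle=d$. In part 2, the inner product moves by at most $\gamma d$, so it cannot reach $0$ or $d$. For part 3, $\langle g,x\rangle$ is uniform modulo $2d$, and at most $4\gamma d+2$ residues are borderline. The bound on wild directions is Hoeffding's inequality. ∎

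For each $z$, the pairs $\{x,x+z\}$ play the role of one induced matching. The direction $g$ is the hidden one: it changes the color, while a typical direction preserves it.

### 2.4 Templates

**Definition 2.** A *$k$-template* consists of a finite set $\Sigma$, the set of *types* $\Omega=\Sigma\times\{0,1\}^k$, a nonempty set $U\subseteq\Omega$, and a symmetric irreflexive relation $\sim_i$ on $\Sigma\times\{0,1\}^i$ for each $i\in[k]$. We require that
$$p\sim_ip'\quad\Longrightarrow\quad pw\in U\ \text{ or }\ p'w\in U\qquad\text{for every }w\in\{0,1\}^{k-i}.\tag{1}$$
Its *closure* is the graph $\Gamma$ on $\Omega$ that joins $pw$ to $p'w'$ whenever $p\sim_ip'$ for some $i$, for all suffixes $w,w'$. The template is *bipartite* if $\Sigma$ is split into two sides and related prefixes always lie on opposite sides.

The optimum will pay only for pairs with equal suffixes, which $U$ covers. The algorithm will have to cover the whole closure. The following lemma is proved in Appendix A.2.

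**Lemma 2.3.** *For every $\epsilon>0$ there is a bipartite template with $\mu(\Gamma)\ge(2-\epsilon)|U|$.*

## 3 An $n^{1+1/(\log\log n)^{O(1)}}$ lower bound for $(2-\epsilon)$-approximation

This section turns a template into a hard distribution for random-order streams.

**Theorem 3.** *Fix a $k$-template and $\eta>0$. There are $c>0$ and a distribution on $n$-vertex graphs, bipartite if the template is, with the following property. For every random-order algorithm with at most $n^{1+c/(\ln\ln n)^{2k}}$ bits, with probability $1-o(1)$:*

- *$\mathsf{opt}\le(|U|/|\Omega|+\eta)\,n$;*
- *the output is not a vertex cover, or it has at least $(\mu(\Gamma)/|\Omega|-\eta)\,n$ vertices.*

**Vertices.** Fix a small constant $\gamma\in(0,1/2)$, and set
$$d_i=\left\lfloor\frac{\ln n}{(\ln\ln n)^{2i}}\right\rfloor\qquad(i\in[k]).\tag{2}$$
Let $X_i$ be the set of tuples $x_i=(x_{i,l})_{i<l\le k}$ with $x_{i,l}\in\mathbb Z_{2d_i}^{d_i}$. In particular, $X_k$ is a single point. Put $N_i=|X_i\times\dots\times X_k|$. Then
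$$d_1\ge\dots\ge d_k\to\infty,\qquad d_1=o(\ln n),\qquad N_1\le n^{1/4}.\tag{3}$$
The vertex set is
$$V=\Omega\times X_1\times\dots\times X_k\times[b],\qquad b=\left\lfloor\frac{n}{|\Omega|N_1}\right\rfloor.$$
We ignore the remaining $O(n^{1/4})$ vertices, which stay isolated, and write $n=|V|$. The components of a vertex $v$ are its *base type* $\theta_1(v)$, its *blocks* $x_1(v),\dots,x_k(v)$, and its *index* in $[b]$.

**Types.** The secret of level $i$ is a tuple $g_i=(g_{i,l})_{i<l\le k}$ of vectors in $\{\pm1\}^{d_i}$. Define $\psi_i(x_i)\in\{0,1\}^k$ to have $l$-th bit $\chi_{g_{i,l}}(x_{i,l})$ for $l>i$, and $0$ for $l\le i$. Let
$$\theta_i(v)=\theta_1(v)+\psi_1(x_1(v))+\dots+\psi_{i-1}(x_{i-1}(v)),$$
where addition acts on the $k$ bits modulo 2. The *type* of $v$ is $\theta_k(v)$.

The map $\theta_i$ depends only on $g_1,\dots,g_{i-1}$, and $\theta_i(v)$ agrees with the type of $v$ in its $\Sigma$-component and its first $i$ bits. For fixed blocks and index, each type arises from exactly one base type. So every type has $n/|\Omega|$ vertices.

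**Pairs.** We call $\{u,v\}$ an *$i$-pair* if:

- $\theta_i(u)=pw$ and $\theta_i(v)=p'w$ for some $p\sim_ip'$ and some $w$;
- $x_{i,l}(v)-x_{i,l}(u)\in\{0\}\cup\{\pm1\}^{d_i}$ for every $l>i$;
- $x_j(u)=x_j(v)$ for every $j>i$.

Its *displacement* is $x_i(v)-x_i(u)$, defined up to a global sign. Its *pattern* $S$ is the set of $l$ for which component $l$ of the displacement is nonzero. Set $R_i(u,v)=2^{-d_i|S|}$ for an $i$-pair of pattern $S$, and $R_i(u,v)=0$ for other pairs. None of these notions depends on $g_i,\dots,g_k$.

Let $g_i^S$ agree with $g_i$ on the components in $S$ and be zero elsewhere. An $i$-pair of pattern $S$ is *special* if its displacement is $\pm g_i^S$.

If the template is bipartite, a pair of vertices is *eligible* when its endpoints lie on opposite sides. Otherwise all pairs are eligible. Every $i$-pair is eligible.

**Labels.** Put $r=\lceil\sqrt{\ln n}\,\rceil$ and $F=r2^r/\gamma$. A *label* $a$ equals $0$ with probability $1-\gamma$, and otherwise is uniform in $[r]$. Define
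$$f(j)=(-1)^j\binom rj\frac{\Pr(a=0)}{\Pr(a=j)}\qquad(0\le j\le r).$$
Then $f(0)=1$ and $|f|\le F$. The $r$-th finite difference of a polynomial $Q$ of degree less than $r$ vanishes, so
$$\mathrm E[f(a)Q(a)]=(1-\gamma)\sum_{j=0}^r(-1)^j\binom rjQ(j)=0.\tag{4}$$

> **The hard input distribution**
>
> **Parameters:** for $i\in[k]$,
> $$D_i=e^{\gamma^2d_i/4},\qquad\rho_i=D_iN_i/n,\qquad h_i=3rF^2\rho_i.$$
>
> 1. Choose all the vectors $g_{i,l}$ independently and uniformly.
> 2. Choose an independent label $a_i(v)$ for every $i\in[k]$ and $v\in V$.
> 3. Independently for each eligible pair, choose a uniform *level* $i\in[k]$, and make the pair a *candidate* with probability $h_i$.
> 4. Independently for each candidate $\{u,v\}$, of level $i$, make it an edge with probability
> $$\frac{F^2\big(a_i(u)+a_i(v)\big)+R_i(u,v)\,f(a_i(u))\,f(a_i(v))}{3rF^2}.\tag{5}$$
> 5. Give every eligible pair an independent uniform *time* in $[0,1]$, and list the edges by increasing time.

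These are valid probabilities. By (3), $h_i\le n^{-3/4+o(1)}$. The numerator of (5) is at most $(2r+1)F^2$. It equals $R_i(u,v)$ if both labels are zero, and otherwise it is at least $F^2-F^2=0$.

The graph is simple, and it is bipartite if the template is. The times are independent of the graph, so step 5 produces a random-order stream.

Call a vertex a *hub* if one of its $k$ labels is nonzero. A level-$i$ pair with $a_i(u)=a_i(v)=0$ is an edge with probability exactly $\rho_iR_i(u,v)$. Hence every level-$i$ edge between non-hubs is an $i$-pair. The edges at hubs serve only as a mask.

We first bound the optimum.

**Claim 3.1.** *With probability $1-o(1)$, there are at most $2k\gamma n$ hubs and $\mathsf{opt}\le(|U|/|\Omega|+4k^2\gamma)\,n$.*

*Proof.* The bound on hubs follows from the Chernoff bound. Call a vertex borderline if some $x_{i,l}$ is borderline for $g_{i,l}$. By Claim 2.2, there are at most $\frac32k^2\gamma n$ such vertices.

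Call a level-$i$ edge between non-hubs wild if some nonzero component $l$ of its displacement is wild for $g_{i,l}$. Fix a vertex $u$ and a pattern $S$. There are $2^{d_i|S|}$ signed displacements, and at most a $2kD_i^{-2}$ fraction of them have a wild component. Each displacement leaves at most $n/N_i$ choices for the other endpoint. The expected number of wild level-$i$ edges is therefore at most
$$n\cdot2^k\cdot2kD_i^{-2}\cdot\frac n{N_i}\cdot\rho_i=O(n/D_i).$$
By Markov's inequality, there are $o(n)$ wild edges with probability $1-o(1)$.

Take all vertices with type in $U$, all hubs, all borderline vertices, and one endpoint of each wild edge. This set has the claimed size. To see that it is a cover, consider a level-$i$ edge $\{u,v\}$ that is not wild and has no hub or borderline endpoint. It is an $i$-pair, and Claim 2.2 gives $\psi_j(x_j(u))=\psi_j(x_j(v))$ for all $j\ge i$. So the types of $u$ and $v$ have related prefixes of length $i$ and equal suffixes. By (1), one of them lies in $U$. ∎

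Next we show that the labels hide $R_i$ completely on sparse sets of candidates.

**Lemma 3.2.** *Let $H$ be a forest of maximum degree at most $r$, and let $R:E(H)\to[0,1]$. Give the vertices independent labels $a(v)$. Then keep each edge of $H$ independently with probability (5), using $a$ and $R$ in place of $a_i$ and $R_i$. The distribution of the set of kept edges does not depend on $R$.*

*Proof.* By inclusion–exclusion, it suffices to consider the probability that all edges of a given set $A\subseteq E(H)$ are kept. This probability is $(3rF^2)^{-|A|}$ times
$$\sum_{B\subseteq A}\ \prod_{e\in B}R(e)\cdot\mathrm E\Bigg[\prod_{uv\in B}f(a(u))f(a(v))\prod_{uv\in A\setminus B}F^2\big(a(u)+a(v)\big)\Bigg].$$
If $B$ is nonempty, some vertex $v$ meets exactly one edge of $B$, because $B$ is a forest. Fix all labels except $a(v)$. The expression inside the expectation becomes $f(a(v))$ times a polynomial in $a(v)$ of degree at most $\deg_H(v)-1<r$. Its expectation is zero by (4). Only the term $B=\emptyset$ remains, and it does not involve $R$. ∎

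We will examine level $i$ at time $\tau_i=D_i^{-1/2}$. At that time, Lemma 3.2 still applies to all the later levels.

**Claim 3.3.** *With probability $1-o(1)$, for all $i<j\le k$, the level-$j$ candidates of time at most $\tau_i$ form a forest of maximum degree at most $r$.*

*Proof.* Each pair belongs to this graph independently with probability at most $\kappa/n$, where
$$\kappa=nh_j\tau_i=3rF^2D_jN_j\,D_i^{-1/2}.$$
By (2), the quantities $\ln(3rF^2)=O(\sqrt{\ln n})$, $\ln D_j=O(d_j)$ and $\ln N_j=O(d_j\ln\ln n)$ are all $o(d_i)$. Hence $\kappa\le D_i^{-1/3}$ for large $n$.

The expected number of cycles is at most $\sum_{\ell\ge3}\kappa^\ell=o(1)$. The expected number of vertices of degree at least $r$ is at most $n\kappa^r=\exp(\ln n-\Omega(rd_i))=o(1)$. ∎

The main lemma says that a valid output must cover almost all special pairs.

**Lemma 3.4.** *Fix $\beta>0$. Suppose that an algorithm uses at most $s=nD_k^{1/4}$ bits and outputs $K$. Let $I$ be the set of non-hubs outside $K$. With probability $1-o(1)$, either $K$ is not a vertex cover, or*
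$$I\text{ contains at most }\beta n^2/N_i\text{ special }i\text{-pairs, for every }i\in[k].\tag{6}$$

*Proof.* We may fix the random string of the algorithm. Also fix a level $i$ and a pattern $S$. There are constantly many choices of $(i,S)$, so it suffices to show that the following event $\mathcal B$ has probability $o(1)$: the set $K$ is a vertex cover, and $I$ contains at least $2^{-k}\beta n^2/N_i$ special $i$-pairs of pattern $S$.

Call a pair *early* if its time is at most $\tau_i$, and *late* otherwise. Let $P$ be the set of early $i$-pairs of pattern $S$ that received level $i$ and whose endpoints both have $a_i=0$. Let $Y$ record which pairs of $P$ are edges.

Partition $P$ by displacement, up to sign, into possibly empty classes $P_1,\dots,P_t$. Here $t=2^{d_i|S|-1}$ if $S\ne\emptyset$, and $t=1$ otherwise. Let $J$ be the index of the class of $\pm g_i^S$. Let $A$ be the set of pairs in $P_J$ with no endpoint in $K$.

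*Step 1: on $\mathcal B$, the set $A$ is large.* Put
$$M=\frac{\tau_i}{2k}\cdot\frac{2^{-k}\beta n^2}{N_i}\ge n^{7/4-o(1)}.$$
Given the secrets, each special pair is early and of level $i$ independently with probability $\tau_i/k$. Consider a fixed vertex set that contains at least $2^{-k}\beta n^2/N_i$ special $i$-pairs of pattern $S$. By the Chernoff bound, at least $M$ of them are early and of level $i$, except with probability $e^{-M/4}$. A union bound over all $2^n$ vertex sets covers the set $I$. Since $I$ has no hubs,
$$\Pr(\mathcal B)\le\Pr\big(|A|\ge M\text{ and }Y\text{ vanishes on }A\big)+o(1).\tag{7}$$

*Step 2: conditioning.* Let $W$ consist of:

- the levels and times of all eligible pairs;
- the secrets $g_1,\dots,g_{i-1}$ and the labels $a_1,\dots,a_i$;
- the sets of candidates of levels greater than $i$;
- the edge indicators of all early pairs outside $P$.

Then $W$ determines $P_1,\dots,P_t$. Call $W$ *good* if, for every $j>i$, the early level-$j$ candidates form a forest of maximum degree at most $r$. By Claim 3.3, $W$ is good with probability $1-o(1)$.

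Let $\Xi$ consist of $g_i,\dots,g_k$ and the edge indicators of all late pairs. Let $\Pi$ be the memory state after the early edges, together with their number. It takes at most $2^{2s}$ values. Conditioned on any good $W$, the following three facts hold.

(a) *The bits of $Y$ are independent Bernoulli$(q)$ with $q=\rho_i2^{-d_i|S|}$, and $Y$ is independent of $\Xi$.* Fix all secrets, labels, levels and times. Distinct pairs then use independent coins in steps 3 and 4, and each pair of $P$ becomes an edge with probability $q$. Neither $W$ nor $\Xi$ involves the coins of the pairs in $P$.

(b) *The secret $g_i$, and hence $J$, is uniform.* The first three items of $W$ are independent of $g_i,\dots,g_k$. Fix these items and all the secrets. Different levels are now independent, because they use separate labels and coins. The distribution of the edges of levels at most $i$ involves only $g_1,\dots,g_{i-1}$. For $j>i$, the labels $a_j$ have not been fixed, so Lemma 3.2 shows that the distribution of the early level-$j$ edges involves no secret. Thus the last item of $W$ has the same distribution for all values of $g_i,\dots,g_k$.

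(c) *$\Pi$ is a function of $Y$, and $A$ is a function of $(\Pi,\Xi)$.* Indeed, $W$ and $Y$ determine the early part of the stream, while $W$ and $\Xi$ determine the late part and $J$.

*Step 3: the information bound.* Apply Lemma 2.1 conditioned on a good $W$. The probability on the right of (7) is then at most
$$\frac{2s/t+1}{qM}\le\frac{4s+2^{kd_i}}{\rho_iM}=O\!\left(\frac{nD_k^{1/4}}{n\,\tau_iD_i}\right)=O\big(D_k^{-1/4}\big)=o(1).$$
Here we used $2^{kd_i}=n^{o(1)}$ and $\tau_iD_i\ge D_k^{1/2}$. ∎

*Proof of Theorem 3.* Take $c=\gamma^2/32$, so that the memory is at most $nD_k^{1/4}$. Assume that the conclusions of Claim 3.1 and Lemma 3.4 hold, and that $K$ is a vertex cover.

Let $\{\omega,\omega'\}$ be an edge of $\Gamma$. Write $\omega=pw$ and $\omega'=p'w'$ with $p\sim_ip'$, and let $S$ be the set of positions $l>i$ where the two types differ. Choose $u$ uniformly among the vertices of type $\omega$, and construct $v$ as follows:

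- set $x_i(v)=x_i(u)+g_i^S$, and $x_j(v)=x_j(u)$ for $j>i$;
- choose the index and the blocks $x_j(v)$, $j<i$, independently and uniformly;
- choose the base type so that $v$ has type $\omega'$.

Then $v$ is uniform among the vertices of type $\omega'$. By Claim 2.2, $\psi_i(x_i(u))$ and $\psi_i(x_i(v))$ differ exactly on $S$. So $\theta_i(u)$ and $\theta_i(v)$ have prefixes $p,p'$ and equal suffixes, and $\{u,v\}$ is a special $i$-pair.

Each possible pair is drawn with probability $|\Omega|^2N_i/n^2$. By (6),
$$\Pr(u\in I)+\Pr(v\in I)\le1+\Pr(u,v\in I)\le1+\beta|\Omega|^2.$$
Hence at least $(1-\beta|\Omega|^2)\,n/|\Omega|$ vertices of type $\omega$ or $\omega'$ lie outside $I$. Sum this over a maximum matching of $\Gamma$ and subtract the hubs:
$$|K|\ge\left((1-\beta|\Omega|^2)\frac{\mu(\Gamma)}{|\Omega|}-2k\gamma\right)n.$$
With Claim 3.1, this proves the theorem for sufficiently small $\beta$ and $\gamma$. ∎

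*Proof of Theorem 1.* By Lemma 2.3, there is a bipartite template with $\mu(\Gamma)\ge(2-\epsilon/2)|U|$. Apply Theorem 3 with $\eta=\epsilon|U|/(8|\Omega|)$, and take $C=2k+1$. On the resulting distribution, the output is a $(2-\epsilon)$-approximate vertex cover with probability $o(1)$. By averaging, the same holds for some fixed graph. ∎

**Remark 3.5.** Theorem 1 also holds for algorithms that are told the number $m$ of edges in advance. Since $\mathrm E f(a)=0$, the mean $\bar m$ of $m$ given the secrets does not depend on them. Given the secrets, disjoint pairs are independent, and $h_i=n^{-1+o(1)}$ under (2). So the variance of $m$ is at most $n^{1+o(1)}$, and $|m-\bar m|\le n^{2/3}$ with probability $1-o(1)$.

Run such an algorithm on the first $\lfloor\bar m-n^{2/3}\rfloor$ edges, which form a random-order stream of a subgraph. Then add one endpoint of each remaining edge. This enlarges the output by $o(n)$ and gives an algorithm to which Theorem 3 applies.

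## 4 An $n^{1+\Omega(1/\log\log n)}$ lower bound for $(2-2^{1-k}-\epsilon)$-approximation by $k$ players

On general graphs, each level can halve the independent set that the algorithm is able to certify.

**Theorem 4.** *Fix $k\ge2$ and $\eta>0$. There is $c>0$ for which the statement below holds for each of the following two classes:*

*(a) $k$-party one-way protocols with messages of at most $n^{1+c/\ln\ln n}$ bits;*

*(b) random-order algorithms with at most $n^{1+c/(\ln\ln n)^{2k}}$ bits.*

*There is an input distribution on which, with probability $1-o(1)$, we have $\mathsf{opt}\le(1/2+\eta)\,n$, while the output is not a vertex cover or has at least $(1-2^{-k}-\eta)\,n$ vertices.*

Theorem 2 follows from (a), since $(1-2^{-k})/(1/2)=2-2^{1-k}$. The statement on independent sets in Section 1.1 follows from (b), by taking complements and a large $k$.

We use the *parity template*. Here $\Sigma$ has one element, $U$ is the set of strings of odd parity, and $p\sim_ip'$ if $p$ and $p'$ have different parities. A common suffix preserves this difference, so (1) holds. Also $|U|/|\Omega|=1/2$.

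**Lemma 4.1.** *For the parity template, every set $I$ that satisfies (6) has*
$$|I|\le\Big(2^{-k}+k\sqrt{2^{k+1}\beta}\Big)\,n.$$

*Proof.* Partition $V$ into *$i$-cells* according to the parity of the first $i$ bits of $\theta_i$, the last $k-i$ bits of $\theta_i$, and the blocks $x_i,\dots,x_k$. There are $2^{k-i+1}N_i$ cells, all of equal size. For $i<k$ we have $\theta_{i+1}=\theta_i+\psi_i(x_i)$, so each $i$-cell lies in a single $(i+1)$-cell, its *parent*. The parent of the two $k$-cells is $V$.

For an $i$-cell $Z$, obtain $Z^+$ by flipping the parity and, if $i<k$, adding $g_{i,i+1}$ to $x_{i,i+1}$. The second change flips bit $i+1$ of $\psi_i$ and no other bit. The two flips cancel in the parity of the first $i+1$ bits of $\theta_{i+1}$. Hence $Z\mapsto Z^+$ is a permutation of the $i$-cells that preserves parents.

Every pair in $Z\times Z^+$ is a special $i$-pair, and each pair arises from at most two cells $Z$. By Cauchy–Schwarz and (6),
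$$\sum_Z\min\{|I\cap Z|,|I\cap Z^+|\}\le\Big(2^kN_i\sum_Z|I\cap Z|\,|I\cap Z^+|\Big)^{1/2}\le n\sqrt{2^{k+1}\beta}.$$

For every $i$ and every $i$-cell $Z$, mark the smaller of $I\cap Z$ and $I\cap Z^+$. Let $I'$ be the unmarked part of $I$. Then $|I\setminus I'|\le kn\sqrt{2^{k+1}\beta}$.

If $I'$ meets $Z$, then it misses $Z^+$. So $I'$ meets at most half of the cells in each parent. By downward induction on $i$, the $i$-cells that meet $I'$ contain at most $2^{-(k-i+1)}n$ vertices in total. Taking $i=1$ gives $|I'|\le2^{-k}n$. ∎

*Proof of Theorem 4.* For (b), use the distribution of Section 3 with the parity template. Claim 3.1 gives $\mathsf{opt}\le(1/2+4k^2\gamma)\,n$ and bounds the number of hubs. By Lemmas 3.4 and 4.1, with probability $1-o(1)$ the output is not a vertex cover or satisfies
$$|K|\ge\Big(1-2^{-k}-k\sqrt{2^{k+1}\beta}-2k\gamma\Big)\,n.$$
It remains to choose $\beta$ and $\gamma$ small.

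For (a), replace (2) by
$$d_1=\dots=d_k=\left\lfloor\frac{\ln n}{4k^2\ln\ln n}\right\rfloor,$$
omit the times, and give the level-$i$ edges to player $i$. Condition (3) still holds, since $N_1\le(2d_1)^{k^2d_1}\le n^{1/4}$. Claim 3.1 and Lemma 4.1 use no other property of the dimensions.

Lemma 3.4 holds for protocols with messages of at most $s=nD_k^{1/4}$ bits, by the same proof with three changes.

- A pair is early if its level is at most $i$. We set $\tau_i=1$, so a pair is still early and of level $i$ with probability $\tau_i/k$.
- $\Pi$ is the message of player $i$ if $i<k$, and the $n$-bit output if $i=k$. In both cases it takes at most $2^{2s}$ values, and fact (c) holds.
- No early pair has level greater than $i$. So every $W$ is good, and Claim 3.3 is not needed.

Now $s=n^{1+\Omega(1/\ln\ln n)}$, and the calculation for (b) completes the proof. ∎

## 5 Conclusions

No single-pass semi-streaming algorithm improves on the greedy ratio for vertex cover by a constant, even on bipartite graphs in random order. With $k$ players and near-linear messages, the optimal ratio on general graphs is $2-2^{1-k}$.

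Our bounds are tight in the ratio, but they do not determine how much space is needed to beat it. They are of the form $n^{1+o(1)}$, because the Ruzsa–Szemerédi structure we use has only $n^{o(1)}$ directions. The proof also relies on there being a single pass, since a second pass could collect the special edges after learning the secrets. Whether a constant number of passes can beat 2 on general graphs is a natural next question.

## A Omitted Proofs

### A.1 Proof of Lemma 2.1

We use standard facts on mutual information, measured in bits [6]. Let $Y_j$ be the restriction of $Y$ to $P_j$. These restrictions are independent, so
$$\sum_{j=1}^t\mathbb I(Y_j;\Pi)\le\mathbb I(Y;\Pi)\le s.$$
Since $\Xi$ is independent of $(Y,\Pi)$ and $J$ is uniform, $\mathbb I(Y_J;\Pi\mid\Xi)\le s/t$.

This conditional information is the relative entropy between two distributions of $(\Xi,\Pi,Y_J)$. The first is the true one. In the second, $Y_J$ is replaced by fresh Bernoulli$(q)$ bits. Let $\delta$ and $\delta'$ be the probabilities of the event in the lemma under these distributions.

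The set $A$ is determined by $(\Pi,\Xi)$, so $\delta'\le(1-q)^M\le2^{-qM}$. Data processing, applied to the indicator of the event, gives
$$s/t\ge\delta\log_2(1/\delta')-1\ge\delta qM-1.$$
This is the claimed bound. ∎

### A.2 Proof of Lemma 2.3

Fix an integer $\lambda\ge3$ with $1/\lambda<\epsilon$, and put $B=2\lambda-1$. Let $\ell$ be large, and set
$$T=\ell^2,\qquad k=T+\ell,\qquad\Sigma=\{\mathrm{left},\mathrm{right}\}\times[T].$$
In this proof, $o(1)$ refers to $\ell\to\infty$.

*The template.* A type with $\Sigma$-component $(\mathrm{side},\delta)$ describes a walk on $\{0,\dots,B\}$, absorbed at $0$ and at $B$. The walk starts at position 1 at time $\delta$. At each time $j>\delta$, an unabsorbed walk moves according to bit $j$. A left walk moves up on 1 and down on 0, and a right walk does the opposite.

Let $U$ be the set of types whose position at time $k$ is nonzero. Let $p\sim_ip'$ if the prefixes lie on opposite sides, both walks have started by time $i$, and their positions at time $i$ sum to at least $B$.

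To check (1), extend related prefixes by the same suffix. The sum of the two positions is constant until one walk is in $\{0,B\}$. At that moment the sum is still at least $B$, so one of the walks is at $B$ and stays there. If that moment never comes, both final positions are nonzero. In either case one of the two types lies in $U$.

*The size of $U$.* In the gambler's ruin problem [7], a fair walk from 1 reaches $a$ before 0 with probability $1/a$, and it is absorbed almost surely. Every walk here has at least $\ell$ steps available. Therefore
$$|U|\le2T\cdot2^k\,(1/B+o(1)).$$

*A matching in the closure.* For a sequence $\sigma$ of $\ell$ up or down steps, define its *height* as the minimum of $B-1$ and the largest position visited by the absorbed walk from 1. Let $t(\sigma)\in\{0,\dots,\ell\}$ be the first step at which the position equals the height. The fraction of sequences of height $a$ tends to
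$$\pi_a=\frac1{a(a+1)}\quad(1\le a\le B-2),\qquad\pi_{B-1}=\frac1{B-1}.$$
Call a sequence *high* if its height is at least $\lambda$. The high sequences form a $1/\lambda-o(1)$ fraction of all sequences.

For $\lambda\le a\le B-1$ we have $1\le B-a<\lambda$ and $\pi_{B-a}>\pi_a$. When $a=B-1$, the last inequality uses $B\ge5$. So for large $\ell$ there is an injection $\sigma\mapsto\sigma'$ that sends each high sequence of height $a$ to a sequence of height $B-a$. The image sequences are not high.

Let $[\mathrm{side},\delta,\sigma]$ be the set of $2^{k-\ell}$ types with the given side and start time whose first $\ell$ steps are $\sigma$. For a high $\sigma$ and $\delta\in[T]$, put $\delta'=\delta+t(\sigma)-t(\sigma')$. At least $T-\ell$ values of $\delta$ give $\delta'\in[T]$.

For these values, every type in $[\mathrm{left},\delta,\sigma]$ is adjacent in $\Gamma$ to every type in $[\mathrm{right},\delta',\sigma']$. Indeed, at time $\delta+t(\sigma)=\delta'+t(\sigma')\le k$, both walks have started and their positions sum to $B$. Match these two sets perfectly, and do the same with the sides exchanged.

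No type is used twice, because $(\delta',\sigma')$ determines $(\delta,\sigma)$ and no $\sigma'$ is high. Hence
$$\mu(\Gamma)\ge2(T-\ell)\cdot2^k\,(1/\lambda-o(1)).$$
It follows that $\mu(\Gamma)/|U|\ge B/\lambda-o(1)=2-1/\lambda-o(1)$, which is at least $2-\epsilon$ for large $\ell$. ∎
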